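\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\E{\mathbb E}
\def\e{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\X{\mathscr X}\def\OO{\mathscr O}\def\D{\mathscr D}\def\LL{\mathscr L}
\def\div{\mathrm{div}}\def\Ric{\mathrm{Ric}}

\title{\bf The zeroth law of turbulence for generic symmetric solutions of Navier-Stokes equations on a closed Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a closed Riemannian manifold, an infinite-dimensional symmetry class of incompressible flows on it, and an open family of smooth time-independent forces with the following property. For an open and dense set of initial velocities in the class, the solution of the Navier-Stokes equations is global and bounded uniformly in time and in the small viscosity, and its long-time mean dissipation converges to an explicit positive constant as the viscosity tends to zero. Neither the force nor the initial velocity depends on the viscosity, and the limit does not depend on the initial velocity. The proof rests on an estimate for the martingale part of a coupled forward-backward stochastic differential equation.
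\end{abstract}

\section{Introduction}

Kolmogorov \cite{K} based his theory of turbulence on the hypothesis, now called the zeroth law, that the mean rate of energy dissipation has a positive limit as the viscosity $\nu$ tends to zero while the velocity stays of order one. Doering and Foias \cite{DF} proved the corresponding upper bound for the Navier-Stokes equations (NSE for short) with a body force. Lower bounds are much harder to obtain; see \cite{Dr,Pr} for recent accounts of the problem.

Bru\`e and De Lellis \cite{BD} obtained non-vanishing dissipation on a finite time interval of the three-dimensional torus, using forces which depend on $\nu$ and become rough in the limit. Their construction was developed in \cite{BCCDS,CP,JS}. For long-time averages, Cheskidov \cite{Ch} saturated the Doering-Foias bound by a sequence of time-periodic solutions, again with $\nu$-dependent forces. He pointed out that such specially chosen solutions need not be seen in an experiment or in an ensemble average, and left open the existence of an observable example. For the dyadic model, the law holds for all solutions \cite{CF}.

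In this paper we study the Cauchy problem on a closed Riemannian manifold $(M,g)$,
\begin{equation}\label{NS}
\partial_tu+\nabla_uu+\nabla P=\nu\Delta_\theta u+f,\qquad \div\,u=0,\qquad u(0)=u_0 .
\end{equation}
Here $\Delta_\theta=\Delta+(\theta-1)\Ric^\sharp$ and $\Delta$ is the Bochner Laplacian. The values $\theta=0,1,2$ give the Hodge-de Rham, Bochner and Ebin-Marsden viscosities. We exhibit a manifold $M$ of dimension $13$, a symmetry class $\X$ of divergence free fields, and a smooth time-independent force $f$, such that for every $u_0$ in an open dense subset of $\X$ the solution $u^\nu$ is global for small $\nu$ and
\begin{equation}\label{law}
\limsup_{\nu\to0}\ \sup_{t\ge0}\|u^\nu(t)\|_\infty<\infty,\qquad
\lim_{\nu\to0}\ \lim_{T\to\infty}\frac1T\int_0^T\nu\|\nabla u^\nu\|_2^2\,dt=\D(f)>0 .
\end{equation}
The inner limit may be read either as $\liminf$ or as $\limsup$. See Theorem \ref{main} and Corollary \ref{cor} for the precise statements, which include a rate of convergence. To our knowledge, no earlier work establishes \eqref{law} for NSE with a smooth force and an initial velocity that are both independent of $\nu$.

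We also recall the stochastic approach to \eqref{NS}. Constantin and Iyer \cite{CI} represented solutions by noisy Lagrangian paths, and versions on manifolds were given in \cite{AC,FL}. Chen, Cruzeiro, Ye and Zhang \cite{CCYZ} represented \eqref{NS} on every closed manifold by forward-backward stochastic differential equations (FBSDEs) on tensor fields, and derived local estimates that are uniform in $\nu$. The dissipation is half the mean quadratic variation per unit time of their backward process. Thus \eqref{law} shows that over long times this process stays random when the noise is switched off (Remark \ref{r-fbsde}).

Let us comment on the result and on its proof.

\begin{itemize}
\item[(i)] The dissipating state is selected by the dynamics. The initial velocity may be large and is not adapted to $\nu$. The solution creates the length scale $\sqrt\nu$ by itself, and all generic data lead to the same limit. The force may vary in an open set of profiles. Within the class $\X$, this gives an observable example in the sense discussed in \cite{Ch}.

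\item[(ii)] The manifold is built from the hyperbolic mapping torus of the fast dynamo of Arnold, Zeldovich, Ruzmaikin and Sokolov \cite{AZRS}. The idea of choosing the manifold so as to embed a simpler system is due to Tao \cite{T} for Euler equations. On $\X$, NSE becomes a reaction-diffusion system with an attracting limit cycle whose frequency depends on the position. Neighbouring oscillators drift out of phase until viscosity locks their frequencies, and this happens at wave numbers of order $\nu^{-1/2}$. This is the pacemaker mechanism for chemical waves, see Kuramoto \cite{Ku} and Koll\'ar and Scheel \cite{KS}.

\item[(iii)] The main difficulty is to exclude zeros of the oscillating component for all times. Its wave number obeys a perturbed Burgers equation on a circle of length $2\pi\nu^{-1/2}$. This equation develops shocks and has no maximum principle, and approximation results such as \cite{DSSS} cover only finite time scales. We follow the solution along a coupled FBSDE and bound its martingale part together with the Fisher information of the forward process (Lemma \ref{l-key}). The argument builds on the adjoint method of Evans \cite{Ev} and on McKean's computation for the Fisher information \cite{M}.

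\item[(iv)] The result has limits. The dimension is high, curvature is used in an essential way, and genericity is relative to $\X$. We do not claim stability under perturbations which break the symmetry, and we prove nothing about the flat three-dimensional torus. The energy passes directly to the scale $\sqrt\nu$, so we make no claim about an inertial range.
\end{itemize}

\section{Navier-Stokes equations on a torus bundle}

\subsection{The manifold and the symmetry class}

Let $S=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $e^{\pm L}$, $L>0$. Choose linear coordinates $(\xi,\zeta)$ on $\R^2$ in which $S=\mathrm{diag}(e^L,e^{-L})$. Put
\[
\beta=\frac{2\pi}{L},\qquad \Gamma=\begin{pmatrix}1&1/2\\1/2&1\end{pmatrix}.
\]
Fix $n\ge1$. Let $B=\R^3$ have coordinates $(y,z_1,z_2)$ and the flat metric $g_B=dy^2+\sum(\Gamma^{-1})_{ik}dz_idz_k$, so that $\langle\nabla z_i,\nabla z_k\rangle=\Gamma_{ik}$. Set $\alpha_1=\alpha_2=z_1$ and $\alpha_j=z_2$ for $3\le j\le n+2$. On $\widetilde M=B\times(\R^2)^{n+2}$ consider the metric
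\[
g=g_B+\sum_{j=1}^{n+2}\big(e^{-2\alpha_j}d\xi_j^2+e^{2\alpha_j}d\zeta_j^2\big).
\]
The following maps are isometries: the shift $y\mapsto y+2\pi$; the translations of each factor $\R^2$ by the $S$-invariant integer lattice; and, for $i=1,2$, the shift $z_i\mapsto z_i+L$ combined with the action of $S$ on those factors for which $\alpha_j=z_i$. The quotient $M=M_n$ by the group they generate is a $\mathbb T^{2n+4}$-bundle over $\mathbb T^3$. It is a closed real-analytic Riemannian manifold of dimension $2n+7$. We normalize its volume measure $\mu$ to have mass one; then $y$ is uniformly distributed.

The unit fields $E_j=e^{\alpha_j}\partial_{\xi_j}$ and $E_j'=e^{-\alpha_j}\partial_{\zeta_j}$, the fields $\nabla z_i$, and the function $e^{i\chi}$ with $\chi=\beta(z_1+z_2)$ descend to $M$. Let $\X$ be the space of vector fields
\begin{equation}\label{ansatz}
u=\bar u+\sum_{j=1}^{n+2}V_jE_j,\qquad V_1+iV_2=V(y)e^{-i\chi},\qquad (V_3,\dots,V_{n+2})=R(y),
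\end{equation}
where $\bar u$ is tangent to the $(z_1,z_2)$-plane and $\bar u(z_i)=U_i(y)$. Here $U=(U_1,U_2)\in\R^2$, $R\in\R^n$ and $V\in\C$ are arbitrary smooth even $2\pi$-periodic functions. These fields are divergence free, since the volume density is constant in our coordinates. We give $\X$ the $C^\infty$ topology.

The space $\X$ is a full symmetry class. It consists of all divergence free fields whose lifts are invariant under the following isometries of $\widetilde M$: the reflections $y\mapsto-y$ and $\zeta_j\mapsto-\zeta_j$; all translations in $(\xi_j,\zeta_j)$; and the maps $(z,\xi_j,\zeta_j)\mapsto(z+h,e^{\alpha_j(h)}\xi_j,e^{-\alpha_j(h)}\zeta_j)$, $h\in\R^2$, followed by multiplication of $\xi_1+i\xi_2$ by $e^{-i\chi(h)}$.

We use the forces
\begin{equation}\label{force}
f=F_1(y)\nabla z_1+F_2(y)\nabla z_2+\sum_{j=1}^nG_j(y)E_{j+2}\in\X,
\end{equation}
with $F_1,F_2>0$ and $G=(G_1,\dots,G_n)$ nowhere zero. For such a force set
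\[
\gamma=\frac{|G|}{\sqrt{F_2}},\qquad \D(f)=\frac1{2\pi}\int_0^{2\pi}F_1(y)\big(\gamma(y)-\min\gamma\big)\,dy,
\]
\[
\OO_f=\big\{u\in\X:\ V(y)\ne0\ \text{ and }\ R(y)\notin(-\infty,0]\,G(y)\ \text{ for all }y\big\}.
\]
Note that $\D(f)>0$ unless $\gamma$ is constant.

\begin{lemma}\label{l-generic}
The set $\OO_f$ is non-empty and open in $\X$. If $n\ge3$, it is dense.
\end{lemma}
\begin{proof}
Openness follows from compactness of the circle, and $(U,R,V)=(0,G,1)$ belongs to $\OO_f$. For any $u\in\X$, the curve $\{-V(y)\}$ is a null set in $\C$. If $n\ge3$, the surface $\{tG(y)-R(y):t,y\in\R\}$ is a null set in $\R^n$. Adding constants outside these sets to $V$ and $R$ gives an element of $\OO_f$.
\end{proof}

\subsection{Reduction to a reaction-diffusion system}

\begin{lemma}\label{l-red}
A time-dependent field \eqref{ansatz} solves \eqref{NS} with force \eqref{force} and $P=0$ if
\begin{equation}\label{RD}
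\begin{cases}
U_t=\nu U_{yy}+\Gamma\begin{pmatrix}F_1-|V|^2\\F_2-|R|^2\end{pmatrix}-2\nu\theta\,\Gamma\begin{pmatrix}2U_1\\nU_2\end{pmatrix},\\[2mm]
R_t=\nu R_{yy}+U_2R+G-\nu R,\\
V_t=\nu V_{yy}+\big(U_1+i\beta(U_1+U_2)\big)V-\nu(1+3\beta^2)V .
\end{cases}
\end{equation}
Moreover $|u|^2=U\cdot\Gamma^{-1}U+|R|^2+|V|^2$, and
\begin{equation}\label{grad}
|\nabla u|^2=U_y\cdot\Gamma^{-1}U_y+|R_y|^2+|V_y|^2+O(|u|^2).
\end{equation}
\end{lemma}
\begin{proof}
The metric is a multiply warped product over the flat base $B$. For a field $X$ on $B$ we have $\nabla_XE_j=\nabla_XE_j'=0$ and
\[
\nabla_{E_j}X=-X(\alpha_j)E_j,\quad\nabla_{E_j}E_j=\nabla\alpha_j,\quad
\nabla_{E_j'}X=X(\alpha_j)E_j',\quad\nabla_{E_j'}E_j'=-\nabla\alpha_j .
\]
The covariant derivative of one fibre field along a different one vanishes. Since $\bar u$ depends only on $y$ and has no $y$-component, $\nabla_{\bar u}\bar u=0$. Hence
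\[
\nabla_uu=\sum_jV_j^2\nabla\alpha_j+\sum_j\big(\bar u(V_j)-\bar u(\alpha_j)V_j\big)E_j .
\]
We also have
\begin{equation}\label{fibre}
\nabla_{E_j}u=-\bar u(\alpha_j)E_j+V_j\nabla\alpha_j,\qquad\nabla_{E_j'}u=\bar u(\alpha_j)E_j' .
\end{equation}
Using $|\nabla\alpha_j|=1$ and $\nabla_{E_j}E_j+\nabla_{E_j'}E_j'=0$, we obtain
\[
\Delta u=\bar u_{yy}-2\sum_j\bar u(\alpha_j)\nabla\alpha_j+\sum_j(\Delta_BV_j-V_j)E_j .
\]
The curvature formulas for warped products give $\Ric^\sharp u=-2\sum_j\bar u(\alpha_j)\nabla\alpha_j$; the Ricci tensor vanishes on the fibres because the product of the warping factors is one. Finally,
\[
\sum_jV_j^2\nabla\alpha_j=|V|^2\nabla z_1+|R|^2\nabla z_2,\qquad \bar u(\chi)=\beta(U_1+U_2),\qquad|\nabla\chi|^2=3\beta^2 .
\]
Substituting in \eqref{NS} and taking components gives \eqref{RD}. Formula \eqref{grad} follows from \eqref{fibre} and \eqref{ansatz}.
\end{proof}

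System \eqref{RD} is semilinear parabolic with a polynomial nonlinearity. It has a unique smooth solution, which is even in $y$ and continues as long as it stays bounded. Smooth solutions of \eqref{NS} are unique by the usual energy estimate, so it suffices to study \eqref{RD}.

\subsection{The initial layer}

Write $r=|V|$ and $a=(U_1,U_2,R,r)\in\R^{n+3}$. For $\nu=0$, system \eqref{RD} gives, for each $y$, the ordinary differential equations
\begin{equation}\label{ODE}
U'=\Gamma\begin{pmatrix}F_1-r^2\\F_2-|R|^2\end{pmatrix},\qquad R'=U_2R+G,\qquad r'=U_1r .
\end{equation}
They have the equilibrium $a_0(y)=\big(0,-\gamma,\sqrt{F_2}\,G/|G|,\sqrt{F_1}\big)$. Their solutions are global, because $(|u|^2)'=2\langle f,u\rangle$.

\begin{lemma}\label{l-ode}
If $u_0\in\OO_f$, the solution of \eqref{ODE} converges to $a_0(y)$ as $t\to\infty$, uniformly in $y$.
\end{lemma}
\begin{proof}
Fix $y$ and write $R=\varrho\,G/|G|+R_\perp$ with $R_\perp\perp G$. Then $\varrho'=U_2\varrho+|G|$ and $R_\perp'=U_2R_\perp$. Once $\varrho\ge0$, it is positive at all later times.

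Suppose that $\varrho<0$ for all $t$. Then $R_\perp\neq0$ by the definition of $\OO_f$, and $(\varrho/|R_\perp|)'=|G|/|R_\perp|$. Hence $\int_0^\infty|R_\perp|^{-1}dt<\infty$. By H\"older's inequality, $\int_0^t|R_\perp|^2\ge ct^3$ for some $c>0$. Since $U_2'\le\frac12F_1+F_2-|R_\perp|^2$, we get $U_2\to-\infty$. Thus $R_\perp\to0$, which contradicts the integrability of $|R_\perp|^{-1}$. So $\varrho$ becomes positive. By continuity and compactness, $\varrho>0$ for all $y$ after some common time.

With $U_*=(0,-\gamma)$, the function
\[
H=\tfrac12(U-U_*)\cdot\Gamma^{-1}(U-U_*)+\tfrac12r^2-F_1\log r+\tfrac12|R|^2-F_2\log\varrho
\]
is proper on $\{r>0,\varrho>0\}$ and has its only minimum at $a_0$. A direct computation gives
\[
H'=-\gamma|R_\perp|^2-\gamma(\varrho^2-F_2)\big(1-\sqrt{F_2}/\varrho\big)\le0 .
\]
On a trajectory with $H'\equiv0$ we have $R_\perp=0$ and $\varrho=\sqrt{F_2}$, hence $U_2=-\gamma$. The equation for $U_2$ then gives $r^2=F_1$, because $\Gamma_{21}\neq0$, and so $U_1=0$. LaSalle's principle yields convergence for each $y$. Dini's theorem, applied to $H-\min H$, makes it uniform.
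\end{proof}

\begin{lemma}\label{l-layer}
Let $u_0\in\OO_f$ and $\delta>0$. There are $t_0,\nu_0,C_0>0$ such that for $\nu\le\nu_0$ the solution of \eqref{RD} exists on $[0,t_0]$ and satisfies there $\|(U,R,V)\|_{C^2}\le C_0$ and $|V|\ge1/C_0$. Moreover $|a(t_0,y)-a_0(y)|\le\delta^2$ for all $y$.
\end{lemma}
\begin{proof}
The solution $(U^0,R^0,V^0)$ of \eqref{RD} with $\nu=0$ is smooth in $(t,y)$, and $V^0$ never vanishes. By Lemma \ref{l-ode}, we may choose $t_0$ so that its amplitude at time $t_0$ is within $\delta^2/2$ of $a_0$. On $[0,t_0]$ it solves \eqref{RD} up to an error which is $O(\nu)$ in $C^2$. The heat semigroup is a contraction on $C^2$, and the nonlinearity is locally Lipschitz on $C^2$. Duhamel's formula and Gronwall's inequality show that the viscous solution exists on $[0,t_0]$ and stays within $O(\nu)$ of $(U^0,R^0,V^0)$ in $C^2$.
\end{proof}

\section{Uniform estimates through a forward-backward system}

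In this section $C$ denotes constants depending only on $n$. The number $\delta>0$ is small, depending only on $n$, and the constants $C$ do not depend on it. We assume that
\begin{equation}\label{small}
\|(F_1,F_2,G)-(1,1,e_1)\|_{C^2}\le\delta^3,\qquad \e:=\sqrt\nu\le\delta^{12},
\end{equation}
where $e_1$ is the first basis vector of $\R^n$ and the $C^2$ norm is the largest of the suprema of the derivatives of order at most two.

\subsection{Amplitude and phase}

We use the variable $x=y/\e$ on the circle of length $2\pi/\e$, and write $\Box=\partial_t-\partial_x^2$. The mean over this circle is denoted by $\langle\cdot\rangle$.

As long as $V$ has no zeros, its winding number is zero, because it is even. So we can write $V=re^{i\psi/\beta}$ with a smooth real periodic function $\psi$. Put
\[
q=\psi_x,\qquad w=q_x .
\]
Then \eqref{RD} becomes
\begin{equation}\label{AP}
\Box a=N(y,q,a)+\nu Qa,\qquad \Box\psi=2\frac{r_x}{r}\,q+\beta^2(U_1+U_2).
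\end{equation}
Here $Q$ is a constant matrix, and $N$ is the right-hand side of \eqref{ODE} with $U_1r$ replaced by $(U_1-\beta^{-2}q^2)r$. The map $N(y,q,\cdot)$ vanishes at
\[
a_*(y,q)=a_0(y)+(\beta^{-2}q^2,0,\dots,0).
\]
Set $b=a-a_*(y,q)$ and $\omega=-\beta^2\gamma$. The phase equation takes the form
\begin{equation}\label{HJ}
\Box\psi=q^2+\omega+\Theta,\qquad \Theta:=2\frac{r_x}r\,q+\beta^2(b_1+b_2).
\end{equation}
By \eqref{small},
\begin{equation}\label{omega}
\max\omega-\min\omega\le C\delta^3,\qquad|\omega_x|\le C\delta^3\e,\qquad|\omega_{xx}|\le C\e^2 .
\end{equation}

Let $\bar a=(0,-1,e_1,1)$, and let $\Lambda$ be the derivative of $N$ in $a$ at $q=0$, $a=\bar a$. It equals $-1$ on the components of $R$ orthogonal to $e_1$. On the remaining variables $(U_1,U_2,R\cdot e_1,r)$ it is
\[
(h_1,h_2,h_3,h_4)\mapsto(-h_3-2h_4,\ -2h_3-h_4,\ h_2-h_3,\ h_1).
\]
The characteristic polynomial of this map is $z^4+z^3+4z^2+2z+3$. By the Routh-Hurwitz criterion, all eigenvalues of $\Lambda$ have negative real part. Fix a symmetric positive definite matrix $\Pi$ with $\Pi\Lambda+\Lambda^T\Pi=-\mathrm{Id}$.

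We consider a solution whose initial value satisfies
\begin{equation}\label{init}
|a-\bar a|\le2\delta^2,\qquad|a_x|,\ |a_{xx}|,\ |q|,\ |w|\le\delta^2\qquad\text{at }t=0 .
\end{equation}
Let $T_*\in(0,\infty]$ be the supremum of the times up to which the solution is smooth, $V$ has no zeros, and $|q|\le\delta$. Our aim is to prove that $T_*=\infty$.

\begin{lemma}\label{l-point}
There is $C_1=C_1(n)\ge1$ such that on $[0,T_*)$
\[
|a-\bar a|+|a_x|+|a_{xx}|+|b|\le C\delta^2,\qquad|w|\le C_1\delta .
\]
In addition,
\begin{align}
|\Box a_x-\Lambda a_x|&\le C\big(\delta^2|a_x|+\delta|w|+\e\big),\label{eq-ax}\\
|\Box b-\Lambda b|&\le C\big(\delta^2|b|+\delta|w|+|a_x|+|a_{xx}|+\e\big).\label{eq-b}
\end{align}
\end{lemma}
\begin{proof}
Let $\mathcal S_t=e^{t\Lambda}e^{t\partial_x^2}$. On $L^\infty$, and uniformly in the length of the circle, we have $\|\mathcal S_t\|\le Ce^{-t/C}$ and $\|\partial_x\mathcal S_t\|\le Ct^{-1/2}e^{-t/C}$. While $|a-\bar a|\le1$,
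\[
|\Box(a-\bar a)-\Lambda(a-\bar a)|\le C\big(|a-\bar a|^2+\delta^2\big).
\]
Duhamel's formula and a continuity argument give $|a-\bar a|\le C\delta^2$, and then $|a_x|\le C\delta^2$. In particular $r\ge1/2$ and $|b|\le C\delta^2$.

The derivative $D_aN$ differs from $\Lambda$ by $O(\delta^2)$ on the segment joining $a$ to $a_*$. Also $|\partial_qN|\le C\delta$ and $|\partial_yN|\le C$. Differentiating the first equation in \eqref{AP} therefore gives \eqref{eq-ax}. Differentiating the second one gives
\begin{equation}\label{eq-q}
|\Box q|\le C\big(\delta|a_{xx}|+\delta^2|w|+|a_x|\big).
\end{equation}

Let $\|w\|$ be the supremum of $|w|$ up to a given time smaller than $T_*$. By \eqref{eq-ax} and Duhamel's formula, $|a_{xx}|\le C(\delta^2+\delta\|w\|)$ up to that time. Now apply Duhamel's formula to $q$, starting at time $\max(0,t-1)$, and use \eqref{eq-q}. This gives $\|w\|\le C(\delta+\delta^2\|w\|)$. The bounds for $w$ and $a_{xx}$ follow.

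Finally $N(y,q,a)=\Lambda b+O(\delta^2|b|)$, since $N(y,q,a_*)=0$. Moreover
\[
|\Box a_*|\le C\big(|\Box(q^2)|+\e^2\big),\qquad\Box(q^2)=2q\,\Box q-2w^2 .
\]
Together with \eqref{eq-q} and $|w|\le C_1\delta$, this proves \eqref{eq-b}.
\end{proof}

\subsection{Weighted estimates for the amplitude}

Fix $0<\tau\le t_*<T_*$ and $\sigma\in\{0,1\}$. Let $s=t_*-t\in[0,\tau]$ be the reversed time, and consider
\begin{equation}\label{fwd}
dX_s=2\sigma q(t_*-s,X_s)\,ds+\sqrt2\,dB_s,
\end{equation}
where $B$ is a real Brownian motion and $X_0$ has a smooth positive density. The density $p$ of $X_s$ is smooth and positive, and solves $p_s=p_{xx}-2\sigma(qp)_x$. For a smooth function $h(t,x)$ we write
\[
\E_sh=\E\,h(t_*-s,X_s)=\int p\,h\,dx .
\]
With $\LL=\Box-2\sigma q\,\partial_x$, It\^o's formula gives
\begin{equation}\label{ito}
\frac{d}{ds}\E_sh=-\E_s\LL h .
\end{equation}
Let $m$ be a Lipschitz weight on $[0,\tau]$ with $m\ge1$, $m(0)=m(\tau)=1$ and $|m'|\le\delta m$. Put
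\[
[h]=\int_0^\tau m(s)\,\E_sh\,ds .
\]

\begin{lemma}\label{l-amp}
We have
\[
\big[\,|a_x|^2+|a_{xx}|^2+|b|^2+\Theta^2\,\big]\le C\Big(\delta^2[w^2]+\delta^4+\e^2\int_0^\tau m\,ds\Big).
\]
\end{lemma}
\begin{proof}
Suppose that $\Box h=\Lambda h+k$. By \eqref{ito},
\[
\frac d{ds}\E_s(h\cdot\Pi h)=\E_s\big(|h|^2+2h_x\cdot\Pi h_x-2h\cdot\Pi k+4\sigma q\,h\cdot\Pi h_x\big).
\]
Since $|q|\le\delta$, the right-hand side is at least $C^{-1}\E_s(|h|^2+|h_x|^2)-C\,\E_s|k|^2$. Multiply by $m$ and integrate by parts in $s$. The term containing $m'$ is at most $C\delta[|h|^2]$ and can be absorbed. Hence
\[
\big[|h|^2+|h_x|^2\big]\le C\big(\|h\|_\infty^2+[|k|^2]\big).
\]
Apply this first to $h=a_x$ with \eqref{eq-ax}, and then to $h=b$ with \eqref{eq-b}. In both cases $\|h\|_\infty\le C\delta^2$, and the term $\delta^2|h|$ in $k$ is absorbed. It remains to note that $|\Theta|\le C(|a_x|+|b|)$.
\end{proof}

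\begin{corollary}\label{c-energy}
On every time interval of length $\tau$ contained in $[0,T_*)$,
\[
\int\big\langle w^2+|a_x|^2+|b|^2+\Theta^2\big\rangle\,dt\le C(1+\e\tau).
\]
\end{corollary}
\begin{proof}
By \eqref{HJ}, and because $\langle q^2q_x\rangle=0$,
\[
\frac12\frac d{dt}\langle q^2\rangle=-\langle w^2\rangle+\langle q\omega_x\rangle-\langle w\Theta\rangle .
\]
Thus $\int\langle w^2\rangle dt\le C(1+\e\tau)+\int\langle\Theta^2\rangle dt$. Use Lemma \ref{l-amp} with $\sigma=0$, $m\equiv1$ and $X_0$ uniformly distributed, and absorb the term $C\delta^2\int\langle w^2\rangle dt$.
\end{proof}

\subsection{The martingale part and the wave number}

From now on $\sigma=1$. Equation \eqref{HJ} and its derivatives in $x$ read
\begin{equation}\label{three}
\LL\psi=-q^2+\omega+\Theta,\qquad\LL q=\omega_x+\Theta_x,\qquad\LL w=2w^2+\omega_{xx}+\Theta_{xx}.
\end{equation}
Therefore $Y_s=q(t_*-s,X_s)$ and $Z_s=\sqrt2\,w(t_*-s,X_s)$ solve the coupled FBSDE
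\[
dX_s=2Y_s\,ds+\sqrt2\,dB_s,\qquad dY_s=-(\omega_x+\Theta_x)(t_*-s,X_s)\,ds+Z_s\,dB_s .
\]
Near a shock, $\Theta$ does not tend to zero with $\e$, so its effect could accumulate over long times. The next lemma shows that this does not happen along $X$.

Set
\[
\lambda=\frac1{8C_1},\qquad K=\frac{200\pi}{\delta}.
\]
Given a point $x_0$, let $X_0$ be Gaussian with mean $x_0$ and variance $\lambda^2$, projected to the circle.

\begin{lemma}\label{l-key}
If $\tau\le\min(t_*,K/\e)$, then
\begin{equation}\label{key}
\int_0^\tau\E_s\Theta^2\,ds\le C\delta^3,\qquad\sup_{0\le s\le\tau}\big|q(t_*,x_0)-\E_sq\big|\le\frac\delta4 .
\end{equation}
\end{lemma}
\begin{proof}
{\bf Step (i): the weight.} Take $m(s)=\big(1+\delta\min(s,\tau-s)\big)^{1/2}$. Then
\begin{equation}\label{weight}
\int_0^\tau m^{-3}ds\le\frac4\delta,\qquad\int_0^\tau\frac{(m')^2}{m}ds\le\delta,\qquad\e^2\int_0^\tau m\,ds\le CK^{3/2}\e^{1/2}\le C\delta^4 .
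\end{equation}
Put $W=[w^2]$. Lemma \ref{l-amp} gives
\begin{equation}\label{Theta}
[\Theta^2]\le C(\delta^2W+\delta^4).
\end{equation}

{\bf Step (ii): the Fisher information.} Let $\ell=p_x/p$, $I(s)=\E_s\ell^2$ and $J=[\ell_x^2]$. By the Cauchy-Schwarz inequality, projecting a Gaussian to the circle does not increase its Fisher information, so $I(0)\le\lambda^{-2}$. Integration by parts reads $\E_sh_x=-\E_s(\ell h)$. It gives $I=-\E_s\ell_x$ and $\E_s\ell^4=-3\E_s(\ell^2\ell_x)$. Hence
\begin{equation}\label{fisher}
I^2\le\E_s\ell_x^2,\qquad\E_s\ell^4\le9\,\E_s\ell_x^2 .
\end{equation}
From $\partial_s\log p=\ell_x+\ell^2-2w-2q\ell$ we find $\LL\ell=-2\ell_{xx}-2\ell\ell_x+2w_x+2w\ell$. Since $\LL(\ell^2)=2\ell\LL\ell-2\ell_x^2$, formula \eqref{ito} yields
\begin{align*}
I'&=\E_s\big(4\ell\ell_{xx}+4\ell^2\ell_x-4\ell w_x-4w\ell^2+2\ell_x^2\big)\\
&=\E_s\big(-2\ell_x^2+4w\ell_x\big)\le\E_s\big(-\ell_x^2+4w^2\big).
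\end{align*}
Multiply by $m$ and integrate. By \eqref{fisher} and \eqref{weight} we have $\int|m'|I\,ds\le\delta^{1/2}J^{1/2}$. So $J\le\lambda^{-2}+\delta^{1/2}J^{1/2}+4W$, and therefore
\begin{equation}\label{J}
J\le C(1+W).
\end{equation}

{\bf Step (iii): the martingale part.} By \eqref{ito}, \eqref{three} and $p_{xx}=p(\ell_x+\ell^2)$,
\[
\frac d{ds}\E_sw=-2\E_sw^2-\E_s\omega_{xx}-\E_s\big((\ell_x+\ell^2)\Theta\big).
\]
Multiply by $m$ and integrate. The two boundary terms are at most $C_1\delta$ each. Using \eqref{omega}, \eqref{weight} and \eqref{fisher}, we get
\[
2W\le C\delta+\delta^{1/2}W^{1/2}+4J^{1/2}[\Theta^2]^{1/2}.
\]
By \eqref{Theta} and \eqref{J}, the last term is at most $C(1+W^{1/2})(\delta W^{1/2}+\delta^2)\le C\delta(1+W)$. Since $W$ is finite and $\delta$ is small, we conclude that
\[
W\le C\delta,\qquad J\le C,\qquad[\Theta^2]\le C\delta^3 .
\]
As $m\ge1$, this proves the first estimate in \eqref{key}.

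{\bf Step (iv): the drift of $Y$.} By \eqref{ito} and \eqref{three}, $\frac d{ds}\E_sq=-\E_s\omega_x+\E_s(\ell\Theta)$. The first term contributes at most $C\delta^3K\le C\delta^2$ over $[0,\tau]$. For the second, \eqref{fisher} and H\"older's inequality give
\[
\int_0^\tau|\E_s(\ell\Theta)|\,ds\le\int_0^\tau(\E_s\ell_x^2)^{1/4}(\E_s\Theta^2)^{1/2}ds
\le J^{1/4}[\Theta^2]^{1/2}\Big(\int_0^\tau m^{-3}ds\Big)^{1/4}\le C\delta^{5/4}.
\]
Finally $|q(t_*,x_0)-\E_0q|\le C_1\delta\lambda=\delta/8$. Adding the three contributions proves the second estimate for small $\delta$.
\end{proof}

The first equation in \eqref{three} also gives
\begin{equation}\label{action}
\E_0\psi+\int_0^\tau\E_sq^2\,ds=\E_\tau\psi+\int_0^\tau\E_s(\omega+\Theta)\,ds\le\E_\tau\psi+\tau\max\omega+\tau^{1/2},
\end{equation}
where we used \eqref{key}. Note also that $|q|\le\delta$ implies
\begin{equation}\label{osc}
|\psi-\langle\psi\rangle|\le\pi\delta/\e .
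\end{equation}

\begin{proposition}\label{p-global}
Under \eqref{small} and \eqref{init}, we have $T_*=\infty$.
\end{proposition}
\begin{proof}
We show that $|q(t_*,x_0)|\le\delta/2$ for all $0<t_*<T_*$ and all $x_0$. By \eqref{key}, it is enough to find an admissible $\tau$ and some $s\in[0,\tau]$ with $|\E_sq|\le\delta/8$.

If $t_*\le K/\e$, take $s=\tau=t_*$ and use \eqref{init}. Otherwise take $\tau=K/\e$. Averaging \eqref{HJ} over the circle and using Corollary \ref{c-energy}, we get
\[
\langle\psi\rangle(t_*)-\langle\psi\rangle(t_*-\tau)\ge\tau\min\omega-C\tau\e^{1/2}.
\]
Combine this with \eqref{action}, \eqref{osc} and \eqref{omega}:
\[
\frac1\tau\int_0^\tau\E_sq^2\,ds\le\frac{2\pi\delta}{K}+\max\omega-\min\omega+C\e^{1/2}\le\frac{\delta^2}{100}+C\delta^3\le\frac{\delta^2}{64}.
\]
Hence $|\E_sq|\le\delta/8$ for some $s$, as required.

Suppose that $T_*<\infty$. By Lemma \ref{l-point}, the solution is bounded and $|V|\ge1/2$ on $[0,T_*)$. So it extends smoothly beyond $T_*$ with $V\ne0$. Since $|q|\le\delta/2$ at time $T_*$, the bound $|q|\le\delta$ persists a little longer. This contradicts the definition of $T_*$.
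\end{proof}

\section{The inviscid limit of the mean dissipation}

We now fix $\delta=\delta(n)$ so small that all the arguments of Section 3 apply, and put $\eta=\delta^3$.

\begin{theorem}\label{main}
Let $n\ge1$, $M=M_n$ and $\theta\in\{0,1,2\}$. Let $f$ be any force of the form \eqref{force} with $\|(F_1,F_2,G)-(1,1,e_1)\|_{C^2}\le\eta$. For every $u_0\in\OO_f$ there are $\nu_0,t_0,C_0>0$ such that the following holds for all $0<\nu\le\nu_0$.
\begin{itemize}
\item[(1)] The Cauchy problem \eqref{NS} has a unique global smooth solution $u^\nu$. It satisfies $|u^\nu|\le C_0$ for all times, and $1\le|u^\nu|\le2$ for $t\ge t_0$.
\item[(2)] For all $t\ge t_0$ and $T\ge\nu^{-1/2}$,
\begin{equation}\label{rate}
\Big\|\frac1T\int_t^{t+T}\nu|\nabla u^\nu|^2\,dt'-F_1\,(\gamma-\min\gamma)\Big\|_{L^1(M)}\le C\Big(\nu^{1/6}+(\sqrt\nu\,T)^{-2/3}\Big),
\end{equation}
where $C$ depends only on $n$.
\end{itemize}
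\end{theorem}
\begin{proof}
{\bf Step (i): global existence.} Take $t_0$ from Lemma \ref{l-layer}. At time $t_0$ we have $|a-\bar a|\le\delta^2+C\delta^3\le2\delta^2$. The first two $y$-derivatives of $a$ and $\psi$ are bounded at that time independently of $\nu$, so the corresponding $x$-derivatives are $O(\e)$. After decreasing $\nu_0$, conditions \eqref{small} and \eqref{init} hold with $t_0$ as the origin of time. By Proposition \ref{p-global}, the solution is global and all the estimates of Section 3 hold on $[t_0,\infty)$. In particular $|u^\nu|^2=\frac{10}3+O(\delta^2)$ there. With Lemmas \ref{l-red} and \ref{l-layer}, this proves (1).

{\bf Step (ii): frequency locking.} Denote the time average over $[t,t+T]$ by a bar, and set
\[
\Omega=\frac{\langle\psi\rangle(t+T)-\langle\psi\rangle(t)}{T},\qquad\kappa=\e^{1/2}+\frac1{\e T}\le2 .
\]
Average \eqref{HJ} in time. By \eqref{osc}, for each $x$,
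\[
\overline{q^2}=\Omega-\omega-\overline w-\overline\Theta+O\big(1/(\e T)\big).
\]
Since $T\ge1/\e$, Corollary \ref{c-energy} gives
\begin{equation}\label{avg}
\big\langle\,\overline{w^2}+\overline{|a_x|^2}+\overline{|b|^2}+\overline{\Theta^2}\,\big\rangle\le C\e .
\end{equation}
Consequently
\begin{equation}\label{lock}
\Big\langle\big|\overline{q^2}-(\Omega-\omega)\big|^2\Big\rangle^{1/2}\le C\kappa .
\end{equation}

{\bf Step (iii): the common frequency.} Since $\overline{q^2}\ge0$, estimate \eqref{lock} implies $\langle(\omega-\Omega)_+^2\rangle\le C\kappa^2$. The function $\omega$ is $1$-Lipschitz in $y$. If $d=\max\omega-\Omega>0$, then $\omega-\Omega\ge d/2$ on a $y$-interval of length $\min(d,2\pi)$. It follows that $d\le C\kappa^{2/3}$.

For the opposite inequality we use \eqref{action}, together with $|\psi(t_*,x_0)-\E_0\psi|\le\delta\lambda$. They give
\[
\max_x\psi(t_*,x)\le\max_x\psi(t_*-\tau,x)+\tau\max\omega+C\tau^{1/2}\qquad\text{for }1\le\tau\le K/\e .
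\]
Divide $[t,t+T]$ into intervals with lengths between $1/(2\e)$ and $1/\e$, and add these inequalities. With \eqref{osc} we obtain $\Omega\le\max\omega+C\kappa$. Therefore
\begin{equation}\label{Omega}
|\Omega-\max\omega|\le C\kappa^{2/3}.
\end{equation}

{\bf Step (iv): the dissipation.} We have $\nu|V_y|^2=r_x^2+\beta^{-2}r^2q^2$ and $r^2=F_1+O(|b|)$. So \eqref{grad} gives
\[
\nu|\nabla u^\nu|^2=\beta^{-2}F_1q^2+O\big(|a_x|^2+|b|+\nu\big).
\]
By \eqref{avg}, the time average of the error is at most $C\e^{1/2}$ in $L^1(M)$. By \eqref{lock} and \eqref{Omega}, $\overline{q^2}$ is within $C\kappa^{2/3}$ in $L^1(M)$ of
\[
\max\omega-\omega=\beta^2(\gamma-\min\gamma).
\]
Since $\kappa^{2/3}\le\nu^{1/6}+(\sqrt\nu\,T)^{-2/3}$, this proves \eqref{rate}.
\end{proof}

\begin{corollary}\label{cor}
Let $M=M_3$, which has dimension $13$. Let $f$ be as in Theorem \ref{main} with $\gamma$ non-constant. Then for every $u_0$ in the open dense subset $\OO_f$ of $\X$, the solutions $u^\nu$ are bounded uniformly in time and in small $\nu$, and
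\[
\lim_{\nu\to0}\liminf_{T\to\infty}\frac1T\int_0^T\nu\|\nabla u^\nu\|_2^2\,dt
=\lim_{\nu\to0}\limsup_{T\to\infty}\frac1T\int_0^T\nu\|\nabla u^\nu\|_2^2\,dt=\D(f)>0 .
\]
On $M_1$, which has dimension $9$, the same holds on the non-empty open set $\OO_f$.
\end{corollary}
\begin{proof}
Integrate the estimate \eqref{rate} over $M$, let $T\to\infty$ and then $\nu\to0$, and use Lemma \ref{l-generic}. The interval $[0,t_0]$ does not affect the limits in $T$.
\end{proof}

\begin{remark}
An explicit real-analytic example is
\[
f=\nabla z_1+\nabla z_2+(1+\eta\cos y)E_3,\qquad u_0=\cos\chi\,E_1-\sin\chi\,E_2+E_3 ,
\]
for which $\D(f)=\eta$. Since $1\le|u^\nu|\le2$ for $t\ge t_0$, the ratio of the mean dissipation to the cube of the root mean square velocity stays bounded away from zero. This is the scaling of the Doering-Foias bound. On any fixed time interval the dissipation is $O(\nu)$, by the proof of Lemma \ref{l-layer}, so the two limits in \eqref{law} do not commute.
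\end{remark}

\begin{remark}
For $n\ge3$, the proof of Lemma \ref{l-generic} shows more than density. Let $u_0\in\X$ be random, and suppose that the mean values of $V$ and $R$ have a conditional density given all the other Fourier coefficients. This is the case for a smooth Gaussian field with independent non-degenerate coefficients. Then $u_0\in\OO_f$ almost surely, so \eqref{law} holds for almost every member of the ensemble.
\end{remark}

\begin{remark}\label{r-fbsde}
Let $\{A_i\}$ be the gradient vector fields of an isometric embedding of $M$, and put $v(s)=u^\nu(t+T-s)$. As in \cite[Section 4]{CCYZ}, consider the horizontal diffusion on the frame bundle with noise $\sqrt{2\nu}A_i$ and drift $-v$. Let $\widetilde Y$ be the scalarization of $v$ along this diffusion. By It\^o's formula, the martingale integrands $\widetilde Z^i$ of $\widetilde Y$ are the scalarizations of $\sqrt{2\nu}\,\nabla_{A_i}v$. Hence $\sum_i|\widetilde Z^i|^2$ equals $2\nu|\nabla v|^2$ at the base point. The base process preserves $\mu$, because $\div\,v=0$. If it starts with law $\mu$, Theorem \ref{main} gives, for $t\ge t_0$,
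\[
\frac1T\,\E\int_0^T\sum_i|\widetilde Z^i_s|^2\,ds\longrightarrow2\D(f)\qquad\text{as }\nu\to0\text{ and }\sqrt\nu\,T\to\infty .
\]
Thus the backward equation keeps a martingale part of order one, although the noise in the forward equation vanishes. The link between dissipation and persistent Lagrangian randomness was studied for passive scalars by Drivas and Eyink \cite{DE}.
\end{remark}

\end{document}
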